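# The Sato–Tate law with error term log log x / log x

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the symmetric power L-functions of a non-CM newform satisfy the classical zero-free region and a log-free zero density estimate, with constants independent of the degree. Consequently the Sato–Tate discrepancy of the primes up to $x$ is unconditionally $O(\log\log x/\log x)$. The best previous bound was $O(\log\log x/\sqrt{\log x})$. For the joint distribution of two forms we obtain $O((\log\log x)^2/\log x)$.

## 1. Introduction

Let $f$ be a non-CM holomorphic newform of even weight $k\ge2$, level $N$ and trivial character. For $p\nmid N$ write $a_f(p)=2p^{(k-1)/2}\cos\theta_p$ with $\theta_p\in[0,\pi]$. The angles are equidistributed for the measure $\frac2\pi\sin^2\theta\,d\theta$ [BLGHT]. The angles of two twist-inequivalent forms are jointly equidistributed for the product measure [Ha, W1].

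### Previous results

Newton and Thorne [NT] proved that every $\mathrm{Sym}^nf$ is cuspidal automorphic. Using this, Thorner [T1] bounded the discrepancy of the angles with $p\le x$ by

$$O\Big(\frac{\log(kN\log x)}{\sqrt{\log x}}\Big).\tag{1.1}$$

In [T2] he obtained the same rate for two forms. There the rate is stated for squarefree levels and elliptic curves, and its square root for general levels. The constant in (1.1) was made explicit in [HIJT]. To my knowledge these are the best unconditional rates; see the recent account in [EK].

The square root comes from the zero-free region. The logarithm of the analytic conductor of $\mathrm{Sym}^nf$ is $O(n\log(kNn))$. The best known zero-free region [T1, T2], however, has width only

$$\frac{c}{n^2\log(kNn(1+|t|))}.$$

So it has remained open whether the classical theory holds uniformly in the degree. Does $L(s,\mathrm{Sym}^nf)$ have a zero-free region of width $c/(n\log(kNn(1+|t|)))$? Are the angles equidistributed at scale $1/n$ once $x$ exceeds a large fixed power of $(kNn)^n$, as in Linnik's theorem? We answer both questions affirmatively.

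The recent zero-free regions of [T3] are for fixed degree, and the recently announced zero-free half-planes (see [Q]) are for Hecke L-functions. Neither applies to these questions, and we use neither.

### New results

Let $r\in\{1,2\}$. Let $f_1,\dots,f_r$ be newforms as above, of weights $k_i$ and levels $N_i$. If $r=2$, assume that they are not character twists of each other. Put

$$N=\prod N_i,\qquad Q=\prod k_iN_i\ge4.$$

Let $\theta_p\in[0,\pi]^r$ be the vector of angles, and let $\mu$ be the product Sato–Tate measure. **All constants, named or implied, are absolute and effective.**

**Theorem A.** *For every box $I\subseteq[0,\pi]^r$ and every $x\ge16$,*

$$\#\{p\le x:\ p\nmid N,\ \theta_p\in I\}=\mu(I)\pi(x)+O\Big(\pi(x)\,\frac{\log(Q\log x)}{\log x}\,(\log\log x)^{r-1}\Big).$$

We index representations by their dimensions. For a vector $\mathbf m$ of $r$ positive integers put $|\mathbf m|=\prod m_i$. Let $L_{\mathbf m}(s)$ denote

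$$L(s,\mathrm{Sym}^{m_1-1}f_1)\quad\text{or}\quad L(s,\mathrm{Sym}^{m_1-1}f_1\times\mathrm{Sym}^{m_2-1}f_2),$$

according as $r=1$ or $2$. It has degree $|\mathbf m|$, and $L_{\mathbf 1}=\zeta$. Inequalities between vectors are meant coordinatewise. Nontrivial zeros are written $\rho=\beta+i\gamma$ and counted with multiplicity.

**Theorem B.** *Let $\mathbf m\neq\mathbf 1$ and let $\rho$ be a zero of $L_{\mathbf m}$.*

(i) *We have*
$$1-\beta\gg\frac1{|\mathbf m|\log(Q|\mathbf m|(1+|\gamma|))}.$$

(ii) *If $r=1$ and $\mathbf m=m$, then*
$$1-\beta\gg\frac{\log\log(8m)}{m\log(Qm(1+|\gamma|))}.$$

Part (ii) is wider than the classical region by an unbounded factor.

For $T\ge1$ put
$$\mathcal L(\mathbf M,T)=|\mathbf M|\log(Q|\mathbf M|T).$$
Let $\mathcal N(\mathbf M,T,\eta)$ be the total number of zeros with $\beta\ge1-\eta$ and $|\gamma|\le T$ of all the $L_{\mathbf m}$ with $\mathbf 1\ne\mathbf m\le\mathbf M$.

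**Theorem C.** *For all $\eta>0$ we have $\mathcal N(\mathbf M,T,\eta)\ll\exp(C\eta\,\mathcal L(\mathbf M,T))$.*

For comparison, the log-free estimate of [T1] treats a single L-function and carries the square of the degree as a factor.

**Corollary D.** *Let $r=1$.*

(i) *Suppose $\delta=\mu(I)>0$ and $x\ge(kN/\delta)^{C/\delta}$. Then the number of $p\le x$ with $p\nmid N$ and $\theta_p\in I$ lies between $\frac12\delta\pi(x)$ and $\frac32\delta\pi(x)$.*

(ii) *For $x\ge16$, all but $O\big(x\log(kN\log x)/(\log x)^2\big)$ primes $p\le x$ satisfy*
$$|a_f(p)|>p^{(k-1)/2}\,\frac{\log\log p}{\log p}.$$

In (i) the previous exponent was $C\delta^{-2}\log(e/\delta)$ [T1]. Part (ii) bounds the exceptional set in the Atkin–Serre conjecture. The previous bound had $(\log x)^{3/2}$ in the denominator [GTW].

We do not obtain the power saving in $x$ that the generalized Riemann hypothesis would give. We also do not treat Hilbert modular forms or nontrivial characters, which [T2] covers.

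### Method

Parts of our argument resemble the method of Wong's paper on strong multiplicity one [W2], which builds on work of Ramakrishnan and Walji [Wa]. One dominates an expression in Hecke eigenvalues by a nonnegative combination of characters. One then evaluates its mean by Clebsch–Gordan decomposition and orders of poles. Small sets of angles are detected by symmetrised trigonometric majorants.

We apply positivity to zeros. Domination by Cauchy–Schwarz, as in [W2], squares the degree. We replace it by a majorant with nonnegative coefficients whose total degree is only linear (§3). We then prove Theorem C together with a Brun–Titchmarsh inequality for the angles, by induction on the scale (§§4–5).

The use of an auxiliary adjoint factor in §3 follows [HR, T2]. The zero detection in §4 is the method of Turán and Gallagher [Ga]; compare [ST]. The decomposition in §6 is Smolyak's hyperbolic cross.

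## 2. Standard facts

Put $\chi_m(\theta)=\sin m\theta/\sin\theta$ and $\chi_{\mathbf m}(\theta)=\prod\chi_{m_i}(\theta_i)$. These functions are orthonormal for $\mu$, and

$$\chi_h\chi_m=\chi_{m-h+1}+\chi_{m-h+3}+\dots+\chi_{m+h-1}\qquad(m\ge h).\tag{2.1}$$

The letter $q$ always denotes a prime power $p^l$ with $p\nmid N$. We define $\theta_q\in[0,\pi]^r$ by $\cos\theta_{i,q}=\cos l\theta_{i,p}$. The coefficient of $q^{-s}$ in $-L_{\mathbf m}'/L_{\mathbf m}$ is then $\Lambda(q)\chi_{\mathbf m}(\theta_q)$.

We use the following consequences of [NT], Deligne's theorem and Rankin–Selberg theory; see [T2, §3].

* For $\mathbf m\ne\mathbf 1$, the completed L-function is entire of order one and satisfies the usual functional equation. Its zeros lie in $0<\Re s<1$. (A pole would force $\mathrm{Sym}^nf_1\simeq\mathrm{Sym}^nf_2$ for some $n\ge1$, contrary to joint equidistribution.)
* The local roots have modulus at most $1$ at every prime.
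* The gamma factor is a product of $|\mathbf m|$ factors $\Gamma_{\mathbb R}(s+\mu_j)$ with $0\le\mu_j\le Q|\mathbf m|$.

We also need that the conductor of $L_{\mathbf m}$ divides $N^{2|\mathbf m|}$. The lifts of [NT] are compatible with the local Langlands correspondence, so only primes $p\mid N$ ramify. At such a prime, the Swan slopes of the parameters of the $f_i$ are at most $\mathrm{ord}_pN$. A ramification subgroup acting trivially on these parameters acts trivially on every tensor construction. The conductor exponent is therefore at most $|\mathbf m|(1+\mathrm{ord}_pN)$, as required.

Now let $s=1+\eta+it$ with $0<\eta\le1$. The Hadamard factorisation [IK, Theorem 5.6] gives

$$\Re\sum_q\frac{\Lambda(q)\chi_{\mathbf m}(\theta_q)}{q^s}+\sum_\rho\Re\frac1{s-\rho}=1_{\mathbf m=\mathbf 1}\,\Re\frac1{s-1}+O\big(\mathcal L(\mathbf m,1+|t|)\big).\tag{2.2}$$

Indeed, each gamma factor contributes $O(\log(Q|\mathbf m|(1+|t|)))$. The conductor and the ramified primes contribute $O(|\mathbf m|\log Q)$. Taking $\eta=1$ shows that there are $O(\mathcal L(\mathbf m,1+|t|))$ zeros with $|\gamma-t|\le1$.

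**Lemma 1.** *Let $\mathbf m\ne\mathbf 1$, $x\ge20$ and $S,Y\ge1$. Let $\varphi$ be smooth and supported in $[x/10,10x]$, with $0\le\varphi\le1$ and $\varphi''\ll(S/x)^2$. Then*

$$\sum_q\Lambda(q)\chi_{\mathbf m}(\theta_q)\varphi(q)\ll\|\varphi\|_1\sum_{|\gamma|\le Y}x^{\beta-1}+\Big(1+\frac{xS^2}Y\Big)\mathcal L(\mathbf m,Y).$$

*Proof.* Restoring the ramified prime powers costs $O(|\mathbf m|\log Q)$. By the explicit formula, the resulting sum equals $-\sum_\omega\int\varphi(y)y^{\omega-1}dy$, where $\omega$ runs over all zeros.

The trivial zeros $-\mu_j-2l$ contribute $O(|\mathbf m|)$. A nontrivial zero contributes $O(\|\varphi\|_1x^{\beta-1})$. After two integrations by parts, its contribution is also $O(xS^2/\gamma^2)$. Use the first bound for $|\gamma|\le Y$ and the second for $|\gamma|>Y$. ∎

## 3. A majorant of linear degree, and Theorem B(i)

Put $W_1=1$. For $m\ge2$ put

$$W_m(\theta)=\frac{13}{20}\cdot\frac{\arctan(40m\sin\theta)}{\sin\theta},$$

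extended by continuity. The function $\arctan$ is increasing and concave on $[0,\infty)$, and $\arctan40>\frac\pi2-\frac1{40}>\frac{20}{13}$. Hence on $[0,\pi]$,

$$W_m(\theta)\ge\min(m,1/\sin\theta)\ge|\chi_n(\theta)|\qquad(1\le n\le m).\tag{3.1}$$

Define $\tau\in(0,1)$ by $2\tau/(1-\tau^2)=40m$, so that $1-\tau\asymp1/m$. Taking the imaginary part of $\log\frac{1+\tau e^{i\theta}}{1-\tau e^{i\theta}}$ gives

$$W_m=\frac{13}{10}\sum_{j\ \mathrm{odd}}\frac{\tau^j}{j}\,\chi_j\qquad(m\ge2).\tag{3.2}$$

Say that a series $F=\sum c_{\mathbf n}\chi_{\mathbf n}$ has *size* $D$ if all $c_{\mathbf n}\ge0$ and

$$\sum_{\mathbf n} c_{\mathbf n}|\mathbf n|\log(R|\mathbf n|)\ll D\log(RD)\qquad\text{for all }R\ge4.$$

The function $\chi_{\mathbf m}$ has size $|\mathbf m|$. By (3.2), so does $W_{\mathbf m}=\prod W_{m_i}(\theta_i)$. By (2.1), multiplication by $\chi_h(\theta_i)^2$ turns size $D$ into size $h^2D$.

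If $F$ has size $D$, summing (2.2) with weights $c_{\mathbf n}$ gives

$$\Re\sum_q\frac{\Lambda(q)F(\theta_q)}{q^s}+\sum_{\mathbf n}c_{\mathbf n}\sum_{L_{\mathbf n}(\rho)=0}\Re\frac1{s-\rho}\le\frac{c_{\mathbf 1}}\eta+O\big(D\log(QD(1+|t|))\big).\tag{3.3}$$

Every term in the sum over zeros is nonnegative. In particular,

$$\sum_q\frac{\Lambda(q)W_{\mathbf M}(\theta_q)}{q^{1+\eta}}\ll\frac1\eta+\mathcal L(\mathbf M,1).\tag{3.4}$$

**Proof of Theorem B(i).** Let $e\ge1$ be the number of $i$ with $m_i\ge2$, and let $A=\prod_{m_i\ge2}\chi_3(\theta_i)^2$. Define three coefficients:

* $w$ is the coefficient of $\chi_{\mathbf 1}$ in $AW_{\mathbf m}$;
* $d$ is the coefficient of $\chi_{\mathbf 1}$ in $A\chi_{\mathbf m}$;
* $b$ is the coefficient of $\chi_{\mathbf m}$ in $A\chi_{\mathbf m}$.

Since $\chi_3^2=\chi_1+\chi_3+\chi_5$, formula (3.2) gives

$$w\le\Big(\frac{13}{10}\Big(1+\frac13+\frac15\Big)\Big)^e=\Big(2-\frac1{150}\Big)^e.$$

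For $m\ge2$, the coefficient of $\chi_m$ in $\chi_3^2\chi_m$ is $\min(3,m)$. The coefficient of $\chi_1$ is $1$ if $m\in\{3,5\}$ and $0$ otherwise. Thus $b\le9$ and $b-d\ge2^e$, so $b-d-w\ge1/150$.

Let $\rho$ be a zero of $L_{\mathbf m}$ and put $\mathcal L=\mathcal L(\mathbf m,1+|\gamma|)$. Apply (3.3) to $AW_{\mathbf m}$ with $t=0$ and to $A\chi_{\mathbf m}$ with $t=\gamma$. By (3.1),

$$0\le\sum_q\frac{\Lambda(q)A(\theta_q)}{q^{1+\eta}}\Big(W_{\mathbf m}(\theta_q)+\chi_{\mathbf m}(\theta_q)\cos(\gamma\log q)\Big)\le\frac{w+d}\eta-\frac b{\eta+1-\beta}+O(\mathcal L).$$

If $1-\beta\le\eta/2000$, this gives $(\frac1{150}-\frac9{2000})\eta^{-1}\ll\mathcal L$. That is false for $\eta=c/\mathcal L$ with $c$ small. Hence $1-\beta>c/(2000\mathcal L)$. ∎

## 4. A Brun–Titchmarsh inequality implies zero density

In this section $\mathcal L=\mathcal L(\mathbf M,T)$ and $X=e^{3\mathcal L}$. Put

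$$v(\theta)=v_{\mathbf M}(\theta)=\prod_i(\sin\theta_i+1/M_i).$$

By (3.1), $1/v\le W_{\mathbf M}$ on $[0,\pi]^r$.

For $B\ge1$, let $\mathrm{BT}(\mathbf M,B)$ be the following statement: for all $T\ge1$, all $u\ge3\mathcal L(\mathbf M,T)$ and all $\alpha\in[0,\pi]^r$,

$$\sum_{\substack{|\log q-u|\le1/T\\ |\theta_{i,q}-\alpha_i|\le1/M_i\ \text{for all }i}}\frac{\Lambda(q)}q\le B\,\frac{v(\alpha)}{|\mathbf M|T}.\tag{4.1}$$

Implied constants in this section do not depend on $B$.

**Lemma 2 (large sieve).** *Assume $\mathrm{BT}(\mathbf M,B)$. Let $g$ be a function for which the inner series below converge absolutely. Then*

$$\sum_{\mathbf m\le\mathbf M}\int_{-2T}^{2T}\Big|\sum_{q>X}\frac{\Lambda(q)\chi_{\mathbf m}(\theta_q)g(q)}{q^{1+it}}\Big|^2dt\ll B\sum_{q>X}\frac{\Lambda(q)}q\,\frac{|g(q)|^2}{v(\theta_q)}.$$

*Proof.* Let $\sum_{\mathbf m\le\mathbf M}\int_{-2T}^{2T}|a_{\mathbf m}(t)|^2dt=1$, and put

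$$G(\theta,u)=\sum_{\mathbf m\le\mathbf M}\chi_{\mathbf m}(\theta)\int_{-2T}^{2T}a_{\mathbf m}(t)e^{-itu}dt.$$

By duality it suffices to prove

$$\sum_{q>X}\frac{\Lambda(q)}q\,v(\theta_q)\,|G(\theta_q,\log q)|^2\ll B.\tag{4.2}$$

Partition $[0,\pi]^r\times[3\mathcal L,\infty)$ into cells with sides $\pi/(4M_i)$ and $1/T$. On a cell, $v$ varies by a factor of at most $2^r$. By (4.1), the left side of (4.2) is

$$\ll\frac B{|\mathbf M|T}\sum_{\text{cells}}\sup_{\text{cell}}|vG|^2.$$

The function $vG$ is a trigonometric polynomial of degree at most $M_i$ in $\theta_i$. Its Fourier transform in $u$ is supported in $[-2T,2T]$. In each variable apply the inequality

$$\sup_J|\psi|^2\le2|J|^{-1}\int_J|\psi|^2+2|J|\int_J|\psi'|^2,$$

valid on any interval $J$, and bound the derivatives by Plancherel's theorem. This gives

$$\sum_{\text{cells}}\sup_{\text{cell}}|vG|^2\ll|\mathbf M|T\,\|vG\|^2_{L^2([-\pi,\pi]^r\times\mathbb R)}.$$

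Finally, consider the map

$$(a_m)_{m\le M}\mapsto\Big(\sin\theta+\frac1M\Big)\sum a_m\chi_m=\sum a_m\sin m\theta+\frac1M\sum a_m\chi_m.$$

It has norm $O(1)$ from $\ell^2$ to $L^2([-\pi,\pi])$. For the first sum this is orthogonality. For the second it follows from Cauchy–Schwarz and $\int_{-\pi}^\pi\chi_m^2\,d\theta=2\pi m$. Applying this in each $\theta_i$, and Plancherel in $u$, gives $\|vG\|_2\ll1$. ∎

The next lemma is a form of Turán's second main theorem (see [Mo, Chapter 5]). We include the proof because §7 needs weights.

**Lemma 3.** *Let $z_1,\dots,z_\nu$ lie in the closed unit disc, with $|z_1|\ge1/2$. Let $b_j\ge0$, and let $K\ge\nu$ be an integer. Put $s_\kappa=\sum_jb_jz_j^\kappa$. Then*

$$\max_{K\le\kappa<2K}|s_\kappa|\ge b_1\,256^{-K}.$$

*Proof.* Call the maximum $s^*$. By Chebyshev's bound for monic polynomials, there is $\xi\in(\frac14,\frac12)$ with $\prod_j\big|\xi-|z_j|\big|\ge16^{-\nu}$. Put $P(w)=\prod(w-z_j)$ and

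$$R(w)=\sum_j\frac{b_jz_j^K}{w-z_j}.$$

For $|w|>1$ we have $R(w)=\sum_{i\ge0}s_{K+i}w^{-i-1}$. So the polynomial $PR$ is the polynomial part of $P(w)\sum_{i<\nu}s_{K+i}w^{-i-1}$. It follows that $|PR|\le\nu2^\nu s^*$ on the unit disc, and hence $|R|\le64^\nu s^*$ on $|w|=\xi$.

The function $R(w)w^{-K}$ is $O(|w|^{-2})$ at infinity. Its residues in $|w|>\xi$ sum to $\sum_{|z_j|>\xi}b_j\ge b_1$. Integrating over $|w|=\xi$ gives $b_1\le4^K64^\nu s^*$. ∎

Put $\Delta=256^4$. For $\kappa\ge2$ define

$$g_\kappa(y)=\eta y^{-\eta}\frac{(\eta\log y)^{\kappa-1}}{(\kappa-1)!},\qquad\mathcal D_{\mathbf m,\kappa}(t)=\sum_{q>X}\frac{\Lambda(q)\chi_{\mathbf m}(\theta_q)g_\kappa(q)}{q^{1+it}}.$$

The inequality $z^j/j!\le a^{-j}e^{az}$, for $z\ge0$ and $a>0$, gives for $y\ge1$

$$g_\kappa(y)\le2^\kappa\eta\,y^{-\eta/2},\qquad g_\kappa(y)\le\Delta^{1-\kappa}\eta\,y^{(\Delta-1)\eta}.\tag{4.3}$$

**Lemma 4.** *Let $\mathbf 1\ne\mathbf m\le\mathbf M$, $|t|\le2T$ and $1/\mathcal L\le\eta\le1/(2\Delta)$. Put $\lambda=\eta\mathcal L$ and $s=1+\eta+it$. Then $L_{\mathbf m}$ has $O(\lambda)$ zeros with $|s-\rho|\le\Delta\eta$. Moreover, for $\kappa\ge2$,*

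$$\sum_{|s-\rho|\le\Delta\eta}\Big(\frac\eta{s-\rho}\Big)^\kappa=-\mathcal D_{\mathbf m,\kappa}(t)+O(\Delta^{-\kappa}e^{4\Delta\lambda}).$$

*Proof.* We have $|\eta/(s-\rho)|^2\le\eta\,\Re\frac1{s-\rho}$. So (2.2), (3.1) and (3.4) give

$$\sum_\omega\Big|\frac\eta{s-\omega}\Big|^2\ll\lambda.\tag{4.4}$$

Here $\omega$ runs over all zeros, the trivial ones contributing $O(\eta^2|\mathbf m|)$. The first assertion follows.

Write $-L'_{\mathbf m}/L_{\mathbf m}=\sum\Lambda_{\mathbf m}(n)n^{-s}$. Differentiating the partial fraction expansion $\kappa-1$ times gives

$$\sum_\omega\Big(\frac\eta{s-\omega}\Big)^\kappa=-\sum_n\frac{\Lambda_{\mathbf m}(n)g_\kappa(n)}{n^{1+it}}.$$

We discard three groups of terms.

* The zeros with $|s-\omega|>\Delta\eta$, which include the trivial ones, contribute $O(\Delta^{-\kappa}\lambda)$ by (4.4).
* The terms $n=q\le X$ contribute $O(\Delta^{-\kappa}e^{3\Delta\lambda}\lambda)$ by (4.3) and (3.4).
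* The ramified terms contribute $\ll\Delta^{-\kappa}\eta|\mathbf m|\sum_{p\mid N}\sum_{l\ge1}p^{-l/2}\log p\ll\Delta^{-\kappa}\lambda$ by (4.3). ∎

**Proposition 5.** *There are absolute constants $C_1\ge1$ and $c_1>0$ such that $\mathrm{BT}(\mathbf M,B)$ implies the following for all $T\ge1$:*

$$\mathcal N(\mathbf M,T,\eta)\le C_1Be^{C_1\eta\mathcal L}\qquad(\eta>0),\tag{4.5}$$

$$\sum_{\mathbf 1\ne\mathbf m\le\mathbf M}\ \sum_{|\gamma|\le T}x^{\beta-1}\le2C_1B\exp\Big(-\frac{c_1\log x}{\mathcal L}\Big)\qquad(\log x\ge2C_1\mathcal L).\tag{4.6}$$

*Proof.* By monotonicity, for (4.5) it suffices to show that $\mathcal N(\mathbf M,T,\eta/2)\ll Be^{O(\lambda)}$ when $\lambda=\eta\mathcal L\ge1$. The total number of zeros with $|\gamma|\le T$ is $\ll|\mathbf M|T\mathcal L\ll e^{3\mathcal L}$. This settles the case $\eta>1/(2\Delta)$.

Let $\eta\le1/(2\Delta)$, and put $K=\lceil C\lambda\rceil$ with $C$ a large constant. Suppose that $|t|\le2T$ and that $L_{\mathbf m}$ has a zero with $|\rho-1-it|\le\eta$. For this zero, $|\eta/(s-\rho)|\ge1/2$.

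Apply Lemma 3, with all weights equal to $1$, to the power sum in Lemma 4. If $C$ is large enough, that sum has at most $K$ terms and the error term is at most $\frac12256^{-K}$. So $|\mathcal D_{\mathbf m,\kappa}(t)|\ge\frac12256^{-K}$ for some $\kappa\in[K,2K)$. Consequently, for all $|t|\le 2T$,

$$\#\{\rho:|\rho-1-it|\le\eta\}\ll\lambda\,256^{2K}\sum_{K\le\kappa<2K}|\mathcal D_{\mathbf m,\kappa}(t)|^2.$$

Integrate over $|t|\le2T$ and sum over $\mathbf m$. The left side becomes at least $\eta\,\mathcal N(\mathbf M,T,\eta/2)$. On the right, Lemma 2, (4.3) and (3.4) give

$$\sum_{\mathbf m}\int_{-2T}^{2T}|\mathcal D_{\mathbf m,\kappa}(t)|^2dt\ll B\,4^\kappa\eta^2\sum_q\frac{\Lambda(q)W_{\mathbf M}(\theta_q)}{q^{1+\eta}}\ll B\,16^K\eta\lambda.$$

This proves (4.5).

By Theorem B(i), there is $c_1>0$ with $\mathcal N(\mathbf M,T,\eta)=0$ for $\eta<2c_1/\mathcal L$. The left side of (4.6) therefore equals

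$$\log x\int_{2c_1/\mathcal L}^\infty\mathcal N(\mathbf M,T,\eta)\,x^{-\eta}d\eta.$$

By (4.5) the integrand is at most $C_1Bx^{-\eta/2}$, and (4.6) follows. ∎

## 5. Induction on the scale, and Theorem C

We deduce (4.1) at one scale from (4.6) at a scale $H$ times coarser. This costs a power of $H$, but it makes the contribution of the zeros exponentially small in $H$.

**Proposition 6.** *There is an absolute constant $B$ such that $\mathrm{BT}(\mathbf M,B)$ holds for every $\mathbf M$.*

*Proof.* We use induction on $|\mathbf M|$. The constants $H\ge10C_1$ and $B\ge1$ are chosen at the end. Implied constants do not depend on them.

Put $h_i=\lceil M_i/H\rceil$ and $M_i'=2h_i-1$. If $M_i\le H$ then $M'_i=1$, and otherwise $M_i'<3M_i/H$. So either $\mathbf M'=\mathbf 1$, or $|\mathbf M'|<3|\mathbf M|/H$. The first case includes the base of the induction and will use no hypothesis. In the second case we may assume $\mathrm{BT}(\mathbf M',B)$.

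*The majorant in the angles.* Let

$$\Phi_h(\theta)=\Big(\frac{\sin(h\theta/2)}{h\sin(\theta/2)}\Big)^4,\qquad F(\theta)=\prod_i\big(\Phi_{h_i}(\theta_i-\alpha_i)+\Phi_{h_i}(\theta_i+\alpha_i)\big).$$

Then $F\ge0$, and $F\gg1$ on the box of angles in (4.1). Since $F$ is even and of degree at most $2h_i-2$ in $\theta_i$, we can write $F=\sum_{\mathbf m\le\mathbf M'}c_{\mathbf m}\chi_{\mathbf m}$.

We have $|\chi_m(\theta)|\sin^2\theta\le|\sin\theta|$, and $\Phi_h(\theta)\ll(1+h|\theta|)^{-4}$ for $|\theta|\le\pi$. Hence

$$|c_{\mathbf m}|\le\prod_i\int_{-\pi}^\pi\Phi_{h_i}(\theta-\alpha_i)|\sin\theta|\,d\theta\ll\prod_i\frac{\sin\alpha_i+1/h_i}{h_i}\le H^4\frac{v_{\mathbf M}(\alpha)}{|\mathbf M|}.\tag{5.1}$$

*The sums over prime powers.* Let $T$ and $u$ be as in (4.1). Put $x=e^u$ and $R=Q|\mathbf M|T$, so that $x\ge R^3$. Fix a smooth $\psi$ with $1_{[-1,1]}\le\psi\le1_{[-2,2]}$, and put $\varphi(y)=\psi(T\log(y/x))$. Since $T\le x^{1/3}$, the classical Brun–Titchmarsh inequality gives

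$$\sum_q\Lambda(q)\varphi(q)\ll x/T.$$

If $\mathbf M'\ne\mathbf 1$, apply Lemma 1 with $S=T$ and $Y=R^4$ to each $\mathbf 1\ne\mathbf m\le\mathbf M'$. The last terms in that lemma total

$$\ll(1+xT^2R^{-4})|\mathbf M|^2\log R\ll x/T.$$

Moreover,

$$\mathcal L(\mathbf M',Y)\le\frac{15}H\mathcal L(\mathbf M,T)\le\frac5H\log x.$$

So (4.6) applies to $\mathbf M'$ at height $Y$. Since $\|\varphi\|_1\ll x/T$, in both cases we obtain

$$\sum_{\mathbf m\le\mathbf M'}\Big|\sum_q\Lambda(q)\chi_{\mathbf m}(\theta_q)\varphi(q)\Big|\ll\frac xT\big(1+Be^{-c_1H/5}\big).\tag{5.2}$$

*Closing the induction.* The left side of (4.1) is $\ll x^{-1}\sum_q\Lambda(q)F(\theta_q)\varphi(q)$. By (5.1) and (5.2), it is at most

$$C_2H^4\big(1+Be^{-c_1H/5}\big)\frac{v_{\mathbf M}(\alpha)}{|\mathbf M|T},$$

where $C_2\ge1$ is independent of $H$ and $B$. Choose $H$ so large that $2C_2H^4e^{-c_1H/5}\le1$, and put $B=2C_2H^4$. Then (4.1) holds. ∎

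Propositions 5 and 6 prove Theorem C. From now on (4.1), (4.5) and (4.6) hold with an absolute $B$.

## 6. Proofs of Theorem A and Corollary D

Put $\ell=\log(Q\log x)$. Sums over $p$ omit the divisors of $N$.

**Proposition 7.** *There is $c_2>0$ such that, if $x\ge16$ and $|\mathbf M|\le c_2\log x/\ell$, then*

$$\sum_{\mathbf 1\ne\mathbf m\le\mathbf M}\Big|\sum_{p\le x}\chi_{\mathbf m}(\theta_p)\Big|\ll\pi(x)E(\mathbf M),\qquad E(\mathbf M)=\exp\Big(-\frac{c_2\log x}{|\mathbf M|\ell}\Big)+\frac1{(\log x)^3}.$$

*Proof.* For small $c_2$, the hypothesis forces $x$ to be large and gives $\ell,|\mathbf M|\le\log x$. Put $S=(\log x)^6$ and $Y=(Q\log x)^{20}$. Then $\mathcal L(\mathbf M,Y)\le21|\mathbf M|\ell$.

Let $\sqrt x\le y<y'\le\min(2y,x)$. Choose $\varphi$ as in Lemma 1, with $y$ in place of $x$, equal to $1$ on $[y,y']$ and supported in $[y-y/S,\,y'+y/S]$. Summed over $\mathbf m$, the errors from smoothing and from higher prime powers are

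$$\ll|\mathbf M|^2\big(yS^{-1}\log x+\sqrt y\big)\ll y(\log x)^{-3}.$$

The last terms in Lemma 1 also total $O(y(\log x)^{-3})$. For small $c_2$ we have $\log y\ge2C_1\mathcal L(\mathbf M,Y)$, so (4.6) bounds the sum over zeros. Thus

$$\sum_{\mathbf 1\ne\mathbf m\le\mathbf M}\Big|\sum_{y<p\le y'}\chi_{\mathbf m}(\theta_p)\log p\Big|\ll yE(\mathbf M).$$

Now sum dyadically, bound the primes $p\le\sqrt x$ trivially, and remove $\log p$ by partial summation. ∎

**Proof of Theorem A.** We may assume $c_2\log x/\ell\ge1$, since otherwise the theorem is trivial. Then $N$ has $O(\log x)$ prime divisors, which are negligible. Let $\mu_x$ be the probability measure giving equal mass to the $\theta_p$ with $p\le x$ and $p\nmid N$. Let $J\ge0$ be the largest integer with $2^J\le c_2\log x/\ell$. It suffices to prove

$$|\mu_x(I)-\mu(I)|\ll(J+1)^{r-1}2^{-J}.\tag{6.1}$$

Write $\|\cdot\|_1$ for the $L^1$ norm for Lebesgue measure on $[0,\pi]^r$. Suppose that $P$ is a linear combination of the $\chi_{\mathbf m}$ with $\mathbf m\le\mathbf M$, where $|\mathbf M|=2^j\le2^J$. Its coefficients are $O(\|P\|_1)$, because $|\chi_m|\sin^2\theta\le1$. Proposition 7 therefore gives

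$$\Big|\int P\,d(\mu_x-\mu)\Big|\ll\|P\|_1\big(\exp(-2^{J-j})+(\log x)^{-3}\big).\tag{6.2}$$

Let $I_1\subseteq[0,\pi]$ be an interval and let $a\ge1$. Take Selberg's majorant and minorant of degree $2^a-1$ [Mo, Chapter 1], and add their values at $\theta$ and $-\theta$. This gives $S_a^\pm$ in the span of $\chi_1,\dots,\chi_{2^a}$ with

$$S_a^-\le1_{I_1}\le S_a^+\ \text{ on }[0,\pi],\qquad\|S_a^+-S_a^-\|_1\ll2^{-a}.$$

Put $S_0^+=1$, $S_0^-=0$ and $V_0=G_0=1$. For $a\ge1$ put

$$V_a=S_a^+-S_{a-1}^+,\qquad G_a=(S_a^+-S_a^-)+(S_{a-1}^+-S_{a-1}^-).$$

Then, for all $a\ge0$,

$$|V_a|\le G_a,\qquad|1_{I_1}-S_a^+|\le G_a,\qquad\|G_a\|_1\ll2^{-a}.$$

If $r=1$ and $I=I_1$, put $P=\sum_{a\le J}V_a$ and $G=G_J$.

If $r=2$ and $I=I_1\times I_2$, denote the polynomials attached to $I_2$ by tildes and put

$$P=\sum_{a+b\le J}V_a\otimes\tilde V_b,\qquad G=2\sum_{a+b=J}G_a\otimes\tilde G_b.$$

In both cases $|1_I-P|\le G$. For $r=2$ this follows from the identity

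$$1_I-P=(1_{I_1}-S_J^+)\otimes1_{I_2}+\sum_{a\le J}V_a\otimes(1_{I_2}-\tilde S_{J-a}^+).$$

Apply (6.2) to each term of $G$ and of $P$. We get

$$\int G\,d(\mu_x+\mu)\ll(J+1)^{r-1}2^{-J},$$

$$\Big|\int P\,d(\mu_x-\mu)\Big|\ll\sum_{j\le J}\frac{(j+1)^{r-1}}{2^j}\big(\exp(-2^{J-j})+(\log x)^{-3}\big)\ll(J+1)^{r-1}2^{-J}.$$

These two bounds give (6.1). ∎

**Proof of Corollary D.** (i) The ratio $\ell/\log x$ decreases as $x$ grows. At $\log x=C\delta^{-1}\log(Q/\delta)$ it is at most $\delta(2+\log C)/C$. Take $C$ large and apply Theorem A.

(ii) An exceptional prime $p\nmid N$ with $\sqrt x<p\le x$ has $|\cos\theta_p|\le\log\log x/\log x$. Apply Theorem A to this interval of angles. The remaining primes number $O(\sqrt x+\log Q)$. ∎

## 7. Proof of Theorem B(ii)

Let $r=1$. By part (i) we may assume that $m$ exceeds any given absolute constant. Let $\rho_0=\beta_0+i\gamma_0$ be a zero of $L_m$. Put

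$$M=2m,\quad T=1+|\gamma_0|,\quad\mathcal L=\mathcal L(M,T),\quad\lambda=\frac{\log\log m}{4C_1\Delta},\quad\eta=\frac\lambda{\mathcal L},\quad s=1+\eta+i\gamma_0.$$

For large $m$ we have $1/\mathcal L\le\eta\le1/(2\Delta)$. We assume $1-\beta_0\le\eta$ and derive a contradiction.

Put $K=\lceil\sqrt{\log m}\,\rceil$ and $h=256^{2K}$. For large $m$ we have $h^4\le m$. Applying (2.1) twice gives

$$\chi_h^2\chi_m=\sum_{2\le j\le M}b_j\chi_j,\qquad b_j\ge0,\quad b_m=h,\quad\sum_j b_j=h^2.$$

By (4.5), the functions $L_j$ with $2\le j\le M$ have altogether $O((\log m)^{1/4})$ zeros with $|s-\rho|\le\Delta\eta$. For large $m$ this is at most $K$.

Apply Lemma 3 to the numbers $\eta/(s-\rho)$ for these zeros, giving weight $b_j$ to each zero of $L_j$. The zero $\rho_0$ supplies $z_1$, with weight $h$. By Lemma 4 and (4.3),

$$256^K=h\,256^{-K}\ll4^K\eta\sum_{q>X}\frac{\Lambda(q)\,\chi_h(\theta_q)^2\,|\chi_m(\theta_q)|}{q^{1+\eta/2}}+h^2\Delta^{-K}e^{4\Delta\lambda}.\tag{7.1}$$

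Since $h^2=\Delta^K$, the last term is at most $\log m\le K^2$. We split the sum over $q$ into two parts.

*Terms with $\sin\theta_q\ge h^{-2}$.* Here $|\chi_m|\le W_{h^2}$ by (3.1). The series $\chi_h^2W_{h^2}$ has size $h^4$. Since $\chi_h^2=\chi_1+\chi_3+\dots+\chi_{2h-1}$, formula (3.2) shows that its constant coefficient is $O(\log h)=O(K)$. By (3.3), these terms contribute

$$\ll K/\eta+h^4\log(Qh)\ll K/\eta+\mathcal L\ll K/\eta.$$

*Terms with $\sin\theta_q<h^{-2}$.* Use $\chi_h^2\le h^2$ and $|\chi_m|\le2/v_M$. By (4.1), each cell from the proof of Lemma 2 contributes $O(1/(MT))$ to $\sum\Lambda(q)|\chi_m(\theta_q)|/q$. The angles in question meet $O(M/h^2)$ intervals of the partition. The factor $q^{-\eta/2}$ sums to $O(T/\eta)$ over the intervals in $\log q$. So these terms contribute

$$\ll h^2\cdot\frac1{MT}\cdot\frac M{h^2}\cdot\frac T\eta=\frac1\eta.$$

Thus (7.1) gives $256^K\ll4^KK+K^2$, which is false for large $m$. Hence $1-\beta_0>\eta$, as claimed. ∎
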